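\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\TR}{\operatorname{TR}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{The flag manifold of the free unitary quantum group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The diagonal torus of the free unitary quantum group $A_u(I_n)$ is the dual of the free group $F_n$, and the quotient by this torus is a free analogue of the flag manifold. We prove that for $n$ large enough the von Neumann algebra of this quotient is the free group factor $L(F_\infty)$. Thus $A_u(I_n)_{red}''$ is a crossed product of a free group factor by a free group. The proof cuts the quotient into a tree of simpler algebras. Each of these is obtained from a Haar unitary matrix by a retraction whose fibers carry a log-concave law.
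\end{abstract}

\maketitle

\section*{Introduction}

The group $U(n)$ is a principal bundle over the flag manifold $U(n)/\mathbb T^n$, and as a measure space it is the product of this manifold with the torus. The same fibration exists for Wang's free analogue $A_u(I_n)$ of $U(n)$ \cite{wan}, with the torus replaced by the dual of the free group $F_n$. The total space and the base are now noncommutative von Neumann algebras, which have to be identified.

Banica \cite{ban} computed the representations of $A_u(I_n)$ and of its deformations $A_u(F)$, and proved that $A_u(I_2)_{red}''\simeq L(F_2)$. De Commer \cite{dec} extended this to all $F\in GL(2,\mathbb C)$, obtaining free Araki-Woods factors. Both proofs rely on the amenability of $SU(2)$ and of its deformations, which has no counterpart at $n\geq3$. There the orthogonal factor $A_o(I_n)_{red}''$ is known not to be a free group factor \cite{bve}. In the unitary case the first $\ell^2$-Betti number is that of $F_2$ \cite{kra}, but we know of no identification of the factor. The recent proof that all the free group factors are isomorphic \cite{oai}, and its sequels \cite{gwi}, \cite{sh2}, do not address this question.

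We identify here the base of the fibration, for $n$ large: it is a free group factor. This shows that $A_u(I_n)_{red}''$ is ``free by free''. We do not decide whether $A_u(I_n)_{red}''$ is itself a free group factor, and we do not treat small values of $n$, or non-unitary matrices $F$.

\section{Definitions and main results}

We introduce here the two algebras to be studied and state the results. The plan of the paper and our conventions follow.

\medskip

(1) $A_u(I_n)$ is the universal $C^*$-algebra generated by the entries of an $n\times n$ matrix $u$ such that $u$ and $\bar u=(u_{ia}^*)$ are unitary. We set $\mathcal M=A_u(I_n)_{red}''$, with its Haar trace $\tau$, and $L=L(F_\infty)$.

\medskip

(2) Let $g_1,\ldots,g_n$ be the generators of $F_n$. The diagonal torus is given by the morphism $A_u(I_n)\to C^*(F_n)$, $u_{ia}\to\delta_{ia}g_a$. It acts on $\mathcal M$ by right translations, $u_{ia}\to u_{ia}\otimes g_a$. In other words, $\mathcal M$ is graded by $F_n$, with $u_{ia}$ of degree $g_a$.

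\begin{definition}
The algebra of the free flag manifold is the subalgebra $\mathcal N\subset\mathcal M$ formed by the elements of trivial degree.
\end{definition}

Our main result is the following:

\begin{theorem}
There exists $n_0$ such that for any $n\geq n_0$:
\begin{enumerate}
\item $\mathcal N\simeq L(F_\infty)$.
\item $\mathcal M\simeq L(F_\infty)\rtimes F_n$, the grading of $\mathcal M$ being that of the crossed product.
\item $\mathcal M\simeq L(F_\infty)\rtimes F_{n-1}$, for a certain action of $F_{n-1}$.
\end{enumerate}
\end{theorem}

By \cite{oai} one can write $L(F_2)$ instead of $L(F_\infty)$. Note that the left translations give an ergodic action of $A_u(I_n)$ on the free group factor $\mathcal N$.

\medskip

(3) For $x\in M_n(M)$ we set $\Tr(x)=\sum_ix_{ii}\in M$. If $u_a$ is the $a$-th column of $u$, the projections $p_a=u_au_a^*$ have sum 1, because $u$ is unitary, and satisfy $\Tr(p_a)=1$, because $\bar u$ is unitary.

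\begin{definition}
A balanced flag over $M$ is a family of $n$ projections of $M_n(M)$ having sum $1$, each of them satisfying $\Tr(p)=1$. We denote by $\mathcal F\subset\mathcal N$ the von Neumann algebra generated by the entries of $p_1,\ldots,p_n$, and by $B_a\subset\mathcal F$ the one generated by the entries of $p_a$.
\end{definition}

In the classical case the entries of the $p_a$ generate all the functions on the flag manifold. Here $\mathcal N$ is made of infinitely many copies of $\mathcal F$, glued along the $B_a$, and Theorem 1 will follow from:

\begin{theorem}
For $n$ large enough we have $\mathcal F*L\simeq L$, and for any $a$ there is an isomorphism $\mathcal F*L\simeq B_a*L$ which is the identity on $B_a$.
\end{theorem}

The idea of the proof is that the columns of a Haar unitary matrix $Z$ form a flag which is balanced up to an error of order $n^{-1/2}$. We project $Z$ on the ``submanifold'' of balanced matrices, and we obtain new generators $(W,\lambda)$, with $W$ balanced and $\lambda$ a normal vector. The law of the flag of $W$ is dictated by the representation theory in \cite{ban}. The law of $\lambda$ given $W$ comes from a Jacobian, as in Weyl's tube formula, and the positive Ricci curvature of the unitary group makes this Jacobian log-concave. This allows us to split off $\lambda$.

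That convex potentials produce free group factors is an idea of Guionnet, Shlyakhtenko and Dabrowski \cite{gsh}, \cite{dgs}, with a conditional version due to Jekel \cite{jek}. Our potential has operator coefficients and is convex only in certain directions, so we give a direct argument, based on the flows of \cite{voi}, \cite{sh1}.

\medskip

Here is the plan of the paper:

-- Section 2: we decompose $\mathcal N$ along a tree, and we deduce Theorem 1 from Theorem 2.

-- Section 3: we prove dimension-free estimates for the smooth functions of $Z$.

-- Section 4: we construct $W$ and $\lambda$.

-- Section 5: we compute the Jacobian, and we prove its log-concavity.

-- Section 6: we prove Theorem 2.

\medskip

{\bf Notations and reminders:}

\medskip

{\em (A) Matrices.} Our von Neumann algebras have separable predual and a faithful normal tracial state $\tau$, preserved by all the inclusions and isomorphisms. For a matrix or tuple $x$ with entries in a Hilbert space, $\|x\|_2^2$ is the sum of the squared norms of the entries. We apply $\tau$, the conditional expectations, and the multiplication by a single element entrywise. The columns of $x$ are denoted $x_a$. The letter $C$ stands for constants independent of $n$.

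\medskip

{\em (B) Coactions.} All the coactions $\alpha:M\to\mathcal M\bar\otimes M$ preserve the trace. A matrix $x$ over $M$ is {\em invariant} if its entries are fixed by $\alpha$. A matrix with $n$ rows is {\em covariant} if $\alpha(x_{ia})=\sum_ju_{ij}\otimes x_{ja}$, which we write $\alpha(x)=ux$. A flag is covariant if $\alpha(p)=upu^*$ for each of its projections. The expectation onto a stable subalgebra commutes with $\alpha$. Consequently coactions extend to free products, also with amalgamation over a stable subalgebra. The coaction on $\mathcal M$ is the comultiplication, which is ergodic, and the coaction on $L$ is trivial.

\medskip

{\em (C) Free products.} We have $M_m(B)*L(\mathbb Z)=M_m(B*L(F_{m^2}))$, see \cite{dyk}. If $z$ is a Haar unitary free from $M$ and $v\in M$ is unitary, then $vz$ and $zv$ are Haar unitaries free from $M$. A free product $M$ of infinitely many ${\rm II}_1$ factors satisfies $M\simeq M*L$, see \cite{dra}. By grouping the terms, this holds as well for the free product of infinitely many copies of any algebra other than $\mathbb C$.

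\medskip

{\em (D) An isomorphism criterion} (Proposition 1.1 in \cite{sh2}). Let $A\subset M_1\subset M_2$. Assume that for any finite set $X\subset M_1$, any $z\in M_2$ and any $\eta>0$ there is an automorphism $\theta$ of $M_2$, identical on $A$, such that $\|\theta(x)-x\|_2<\eta$ for $x\in X$, and such that $z$ is at $L^2$-distance less than $\eta$ from $\theta(M_1)$. Then there is an isomorphism $M_1\simeq M_2$ which is the identity on $A$.

\medskip

{\em (E) Kernels.} Let $\mathcal H=L^2(M)\otimes L^2(M)$ be the coarse bimodule, with its involution $x\otimes y\to y^*\otimes x^*$. A {\em kernel} is a matrix over $M\bar\otimes M^{op}$, viewed as an operator between spaces of matrices or tuples over $\mathcal H$. We denote by $\|T\|$ its operator norm, by $\TR(T)$ the sum of the values of $\tau\otimes\tau$ on its diagonal entries, and we set $\|T\|_{HS}^2=\TR(T^*T)$. These numbers do not change when $M$ is enlarged. For $x,y\in M_m(M)$ we have:
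$$\TR(Y\to xYy)=\tau(\Tr x)\,\tau(\Tr y)$$

A kernel with entries in the algebraic tensor product acts on any bimodule. The bimodule $L^2(M*L)\ominus L^2(M)$ is a multiple of $\mathcal H$.

\section{Reduction to balanced flags}

In this section $n\geq2$ is arbitrary. All that we need from representation theory is:

\begin{lemma}
Let $M$ be endowed with a coaction.
\begin{enumerate}
\item The entries of any covariant balanced flag over $M$ have the same joint distribution as those of $p_1,\ldots,p_n$.
\item If $v\in M_n(M)$ is covariant, with $v,\bar v$ unitary, its entries have the same joint $*$-distribution as those of $u$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $(q_a)$ be the flag, and fix $a_1,\ldots,a_k$. By covariance the numbers $\tau((q_{a_1})_{i_1j_1}\ldots(q_{a_k})_{i_kj_k})$ are the coordinates of a fixed vector of $(u\otimes\bar u)^{\otimes k}$. The fixed vectors are spanned by the noncrossing pairings (section 4 of \cite{ban}), so ours is determined by its scalar products with these pairings. A noncrossing pairing always joins two neighbouring indices, and the sum over this pair is computed by $\Tr(q_a)=1$ or by $q_aq_b=\delta_{ab}q_a$. By induction on $k$, the scalar products do not depend on the flag.

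(2) The proof is the same, with $\sum_iv_{ia}^*v_{ib}=\sum_iv_{ia}v_{ib}^*=\delta_{ab}$.
\end{proof}

Let $\mathcal F',B_a'$ be the images of $\mathcal F,B_a$ by the automorphism $u\to\bar u$ of $\mathcal M$. Let $E_a\subset M_2(\mathcal M)$ be generated by the elements $u_{ia}\otimes e_{12}$, $i=1,\ldots,n$. Its diagonal corners are $B_a$ and $B_a'$. Since $\sum_iu_{ia}u_{ia}^*=\sum_iu_{ia}^*u_{ia}=1$, the projections $e_{11},e_{22}$ have the same central trace in $E_a$. Thus there is a unitary $d_a\in\mathcal M$ with $d_a\otimes e_{12}\in E_a$. It has degree $g_a$, and:
$$d_a^*B_ad_a=B_a'\quad,\quad u_{ia}d_a^*\in B_a$$

We extend $g_a\to d_a$ into a representation $g\to d_g$ of $F_n$. The existence of this graded representation shows that $\mathcal M=\mathcal N\rtimes F_n$. Since $\mathcal F$ and the $d_a$ generate $\mathcal M$, the algebras $d_g\mathcal Fd_g^*$ generate $\mathcal N$.

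The next statement says that $d_a$ is the stable letter of an HNN extension, in the $2\times2$ matrix picture of Ueda \cite{ued}:

\begin{lemma}
Let $\mathcal M^a\subset\mathcal M$ be generated by $\mathcal F,\mathcal F'$ and by the $d_b$ with $b\neq a$. Then $M_2(\mathcal M^a)$ and $E_a$ are free over $B_a\oplus B_a'$.
\end{lemma}

\begin{proof}
We can assume $a=n$. Define abstract algebras by $D_0=M_2(\mathcal F*\mathcal F')$ and $D_b=D_{b-1}*_{B_b\oplus B_b'}E_b$. They carry coactions, by (B). We have $D_n=M_2(M)$ for a certain $M$. The generators of $E_b$ take the form $v_{ib}\otimes e_{12}$, and the $v_{ib}$ generate $M$. The columns of $v$ are isometries, whose ranges form the flag of $\mathcal F$, so $v$ is unitary. Similarly $\bar v$ is unitary. By Lemma 1 (2), $v\to u$ extends into an isomorphism $D_n\simeq M_2(\mathcal M)$, and this maps $D_{n-1}$ onto $M_2(\mathcal M^n)$.
\end{proof}

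Let $\Gamma\subset F_n$ be generated by the elements $g_ag_n^{-1}$, so that $F_n=\Gamma*\langle g_n\rangle$. The set $\Gamma\cup\Gamma g_n$ spans a subtree of the Cayley tree, with edges $\{g,gg_a\}$, $g\in\Gamma$. We attach to a vertex $g$ the algebra $d_g\mathcal Fd_g^*$ if $g\in\Gamma$, and the algebra $d_g\mathcal F'd_g^*$ otherwise. We attach to the edge $\{g,gg_a\}$ the algebra $d_gB_ad_g^*$, which is contained in those of its two ends. Let $\mathcal T\subset\mathcal N$ be generated by all the vertex algebras. It is normalized by the $d_g$, $g\in\Gamma$.

\begin{proposition}
With the above notations:
\begin{enumerate}
\item The two algebras generated by the vertices on either side of an edge are free over the algebra of this edge.
\item $\mathcal N$ is the free product of the algebras $d_g\mathcal Td_g^*$, $g\in F_n/\Gamma$.
\item $\mathcal M\simeq(\mathcal T*L)\rtimes\Gamma$.
\end{enumerate}
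\end{proposition}

\begin{proof}
(1) By translation we can assume that the edge is $\{1,g_a\}$. Set $d=d_a$, and consider words $x_0d^{s_1}x_1\ldots d^{s_k}x_k$ with $s_j=\pm1$ and $x_j\in\mathcal M^a$ homogeneous. Call such a word reduced if $k\geq1$, if $x_j\perp B_a'$ when $x_j$ stands between $d$ and $d^*$, in this order, and if $x_j\perp B_a$ when it stands between $d^*$ and $d$. By Lemma 2 the reduced words are orthogonal to $\mathcal M^a$. The degrees of the initial segments of a word are vertices of the Cayley tree, and each letter $d^{\pm1}$ crosses an edge.

Write the two algebras as $M_1$ and $dM_2d^*$. The algebra $M_1$ is spanned by words of trivial degree which never cross $\{1,g_a\}$. Reducing a word only removes crossings. Thus $M_1\ominus B_a$ lies in the closed span of $\mathcal M^a\ominus B_a$ and of reduced words of this kind. In these words $x_0$ has nontrivial degree if $s_1=1$, and $x_k$ has nontrivial degree if $s_k=-1$. The same holds for $M_2\ominus B_a'$, with the edge $\{1,g_a^{-1}\}$ and with opposite signs. The elements of nontrivial degree are orthogonal to $B_a$ and $B_a'$. Therefore an alternating product $y_1(dy_2d^*)y_3\ldots$ of at least two such elements is a reduced word, and has trace zero.

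(2) Let $\mathcal Q$ be generated by the elements $u_{ia}u_{jb}^*$. The formula $d_a=\sum_i(d_au_{ia}^*)u_{ia}$ shows that $\mathcal Q$ contains $\mathcal T$ and the $d_g$, $g\in\Gamma$. Let $z$ be a Haar unitary free from $\mathcal M$. By Lemma 1 (2) there is an embedding given by $u\to uz$. It fixes $\mathcal Q$ and maps $d_n\to d_nz$, so $d_n$ is a Haar unitary free from $\mathcal Q$. (This is the argument used in \cite{ban} at $n=2$.)

Now consider $x_1d_{h_1}x_2\ldots d_{h_{k-1}}x_k$, with $x_j\in\mathcal T$ of trace zero and $h_j\notin\Gamma$. Writing each $h_j$ as a reduced word in $\Gamma*\langle g_n\rangle$, we obtain nonzero powers of $d_n$ alternating with elements of $\mathcal Q$ of trace zero. Thus the product has trace zero.

(3) For the same reason, the elements $d_gd_nd_g^*$, $g\in\Gamma$, are free Haar unitaries, free from $\mathcal T$. Together with $\mathcal T$ they generate the part of trivial degree for the grading obtained by killing $g_n$.
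\end{proof}

\begin{proof}(of Theorem 1, assuming Theorem 2) Enumerate the vertices of our tree so that each initial segment is connected, and let $\mathcal T_k$ be generated by the first $k$ vertex algebras. By Proposition 1 (1) we have $\mathcal T_{k+1}\simeq\mathcal T_k*_{B_a}\mathcal F$ for some $a$. Thus Theorem 2 gives isomorphisms, identical on $\mathcal T_k$:
$$\mathcal T_{k+1}*L\simeq\mathcal T_k*_{B_a}(\mathcal F*L)\simeq\mathcal T_k*_{B_a}(B_a*L)\simeq\mathcal T_k*L$$

The algebras $\mathcal T_k*L^{*k}$ increase to $\mathcal T*L^{*\infty}$. The first one is isomorphic to $L$, and each of the others is the free product of the preceding one with a copy of $L$. Hence $\mathcal T*L\simeq L$, which gives (3). By Proposition 1 (2) and by (C) we have
$$\mathcal N\simeq\mathcal T^{*\infty}\simeq\mathcal T^{*\infty}*L\simeq(\mathcal T*L)^{*\infty}\simeq L$$
and this gives (1) and (2).
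\end{proof}

\section{Lipschitz estimates}

We prove the two assertions of Theorem 2 at the same time. From now on $(m,e,B)$ is one of the following triples:
$$(n,1,\mathbb C)\quad,\quad(n-1,1-p_n,B_n)$$

In both cases $e\in M_n(B)$ is a projection with $\Tr(e)=m$, so there is an isometry $W_0\in M_{n,m}(B)$ with range $e$. Let $M=B*L(F_{m^2})$, let $V$ be a Haar unitary such that $M_m(M)=M_m(B)*W^*(V)$, and set:
$$Z=W_0V\quad,\quad\eps=m^{-1/4}$$

Since $ZZ^*=e$, the entries of $Z$ generate $M$.

\begin{lemma}
The coaction on $B$ extends to $M$, with $Z$ covariant. If $x$ is invariant then $E_B(x)=\tau(x)$, and if $x$ is covariant then $E_B(x)=0$.
\end{lemma}

\begin{proof}
Let $c$ be an $n\times m$ matrix of free circular variables, free from $B$. Its moments are sums over noncrossing pairings, so there is a coaction on $B*W^*(c)$ which makes $c$ covariant. A computation of the $B$-valued covariances shows that the entries of $W_0^*c$ are again free circular variables, free from $B$. Thus $W_0^*c$ is circular and free from $M_m(B)$, and we can take for $V$ its polar part \cite{vdn}. Then $Z$ is the polar part of $ec$, so it is covariant.

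The invariant elements of $\mathcal M$ are the scalars. Its covariant columns are the linear combinations of the $u_a$, whose entries are orthogonal to $B$. This gives the last assertion.
\end{proof}

Let $\mathcal P\subset M$ be the $*$-algebra generated by $B$ and by the entries of $V$. For any $m\times m$ matrix $Y$ over an $M$-bimodule there is a unique derivation $d_Y$ of $\mathcal P$, zero on $B$, such that:
$$d_YZ=ZY\quad,\quad d_YZ^*=-YZ^*$$

For a matrix $x$ over $\mathcal P$ we denote by $dx$ the kernel $Y\to d_Yx$. Note that $\|dx^*\|=\|dx\|$.

For a kernel $T$ with values in $M_{k,l}(\mathcal H)$, let $\|T\|_{rc}$ be the supremum of the $HS$ norms of the kernels $yT(\cdot)$ and $T(\cdot)y'$, over the rows $y$ and the columns $y'$ over $M$ with $\|y\|_2,\|y'\|_2\leq1$. We have:
$$\|TT'\|_{rc}\leq\|T\|_{rc}\|T'\|\quad,\quad\|T\|_{rc}\leq\sqrt{\max(k,l)}\,\|T\|$$

Finally, let $S=m^{-1/2}(\ell+\ell^*)$, where $\ell$ is an $m\times m$ matrix of creation operators, with $\ell_{ij}^*x\ell_{kl}=\delta_{ik}\delta_{jl}\tau(x)$ for $x\in M$. This is a semicircular variable of variance 1, free from $M_m(M)$. For any algebraic kernel $T$ on $M_m(\mathcal H)$ we have:
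\begin{equation}\label{trace}
\TR(T)=m\,\tau\Tr(S\,T(S))
\end{equation}

The inequality below is a free version of the Maurey-Pisier inequality \cite{pis}:

\begin{lemma}
The following hold:
\begin{enumerate}
\item $\TR(dx)=0$ for any $x\in M_m(\mathcal P)$.
\item $\|x-E_B(x)\|\leq C\|d_Sx\|$ for any $x\in\mathcal P\otimes\mathcal B$, where $\mathcal B$ is any $C^*$-algebra of coefficients.
\item $\|x-E_B(x)\|\leq C\eps^2\|dx\|_{rc}$ for any matrix $x$ over $\mathcal P$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $s=s^*$ be free from $M_m(M)$. By (C) there is a one-parameter group of automorphisms $\gamma_t$, fixing $M_m(B)$ and $s$, such that $\gamma_t(V)=Ve^{its}$. Its generator is $id_s$.

(1) Take $s=S$, differentiate the constant function $\tau\Tr(S\gamma_t(x))$, and use (\ref{trace}).

(2) Take $s$ uniformly distributed on $[-\pi,\pi]$. Then $Ve^{is}$ is a Haar unitary free from $M_m(M)$, so $E_M(\gamma_1(x))=E_B(x)$. Hence:
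$$\|x-E_B(x)\|\leq\|x-\gamma_1(x)\|\leq\|d_sx\|$$

In a commutative algebra free from $M_m(M)$, choose a sign $\kappa$ whose conditional expectation given $s$ is $s/\pi$, and a variable $r$ independent of $s,\kappa$, distributed as $|S|$. We can take $S=\kappa r$. Then $\tau(r)\pi^{-1}d_sx$ is a conditional expectation of $d_Sx$, so $\|d_sx\|\leq C\|d_Sx\|$.

(3) With $T=dx$ we have $d_Sx=\eps^2(T(\ell)+T(\ell^*))$. The element $T(\ell)^*T(\ell)$ is a matrix over $M$, whose quadratic form at a column $y'$ is $\|T(\cdot)y'\|_{HS}^2$. Thus $\|T(\ell)\|\leq\|T\|_{rc}$, and similarly $\|T(\ell^*)\|\leq\|T\|_{rc}$.
\end{proof}

By (1) applied to products $yxz$, the map $d$ is closable for the operator norms. We keep the notation $d$ for its closure, to which (1) and (3) extend.

Given an $n\times m$ matrix $x$ over $M$ and an $m$-tuple $h$ over a bimodule, we set:
$$h\cdot x=(h_ax_{ia})_{ia}\quad,\quad\rho(x)=\max_a\|\Tr(x_ax_a^*)\|^{1/2}$$

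The kernel $\Lambda_x:h\to h\cdot x$ has norm at most $\rho(x)$, on any bimodule. We also have $\|\Lambda_x\|_{rc}\leq\|x\|$, because the two squared $HS$ norms to be estimated are:
$$\sum_{ij}\tau(y_j^*y_i)\,\tau((xx^*)_{ij})\quad,\quad\sum_{ia}\|x_{ia}y'_a\|_2^2$$

We will work in three Banach spaces, obtained by completion from matrices over $\mathcal P$:

-- $\mathcal X$, from the covariant $n\times m$ matrices, with $\|x\|_*=\|x\|+\eps\|dx\|$.

-- $\mathcal A$, from the invariant $m\times m$ matrices, with the same norm.

-- $\mathcal L$, from the invariant $m$-tuples with $\tau(\lambda_a)=0$ for all $a$, with $\|\lambda\|_*=\eps\|d\lambda\|$.

The norm of $\mathcal X$ and $\mathcal A$ is submultiplicative. The weight $\eps$ is chosen so that the other operations that we need are bounded independently of $n$:

\begin{lemma}
Let $x,y\in\mathcal X$ and $\lambda\in\mathcal L$.
\begin{enumerate}
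\item $\|\lambda_a\|\leq C\eps^2\|d\lambda\|$.
\item $\rho(x)\leq C(\|x\|+\eps^2\|dx\|)$.
\item $\|\lambda\cdot x\|\leq C\eps^2\|d\lambda\|(\|x\|+\|dx\|)$, and $\|\lambda\cdot x\|_*\leq C\|\lambda\|_*\|x\|_*$.
\item The tuple $\beta(x,y)_a=\Tr(x_ay_a^*)-\tau\Tr(x_ay_a^*)$ belongs to $\mathcal L$, and $\|\beta(x,y)\|_*\leq C\|x\|_*\|y\|_*$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) This follows from Lemma 3 and Lemma 4 (3).

(2) The element $\Tr(x_ax_a^*)$ is invariant, its trace is at most $\|x\|^2$, and its derivative has norm at most $2\rho(x)\|dx\|$. As in (1), we obtain $\rho(x)^2\leq\|x\|^2+C\eps^2\rho(x)\|dx\|$.

(3) We have $d(\lambda\cdot x)=\Lambda_xd\lambda+\lambda\cdot dx$. By (1), and since $\sqrt n\,\eps^2\leq2$:
\begin{eqnarray*}
\|d(\lambda\cdot x)\|&\leq&\|d\lambda\|\,(\rho(x)+C\eps^2\|dx\|)\\
\|d(\lambda\cdot x)\|_{rc}&\leq&\|d\lambda\|\,(\|x\|+C\|dx\|)
\end{eqnarray*}

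The matrix $\lambda\cdot x$ is covariant, so we conclude by Lemma 3, Lemma 4 (3) and (2).

(4) We have $\|d\beta(x,y)\|\leq\rho(x)\|dy\|+\rho(y)\|dx\|$, and we apply (2).
\end{proof}

\section{Balancing the columns}

Let $x\in M_{n,m}(M)$ be an isometry with range $e$. Its default of balance is the following tuple, whose sum is zero:
$$\nu(x)_a=\Tr(x_ax_a^*)-1$$

We define a kernel $N_x$, from tuples to $m\times m$ matrices, by:
$$(N_xh)_{ab}=x_a^*(h_b-h_a)x_b\quad,\quad{\rm i.e.}\quad N_xh=x^*(h\cdot x)-(h^*\cdot x)^*x$$

It vanishes on the constant tuples, and maps self-adjoint tuples to skew-adjoint matrices. Its adjoint, with values in the tuples of sum zero, is:
$$(N_x^*Y)_a=\sum_b\big(\Tr(x_bY_{ba}x_a^*)-\Tr(x_aY_{ab}x_b^*)\big)$$

This is the derivative of $\nu$ in the direction $\delta x=xY$, $\delta x^*=-Yx^*$. Thus the range of $N_x$ is the normal space to the level set of $\nu$.

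Since $\|Z\|=\|dZ\|=1$, Lemma 5 gives:
\begin{equation}\label{default}
\rho(Z)\leq C\quad,\quad\|d\nu(Z)\|\leq C\quad,\quad\|\nu(Z)_a\|\leq C\eps^2
\end{equation}

\begin{lemma}
$\|N_Z^*N_Zh-2h\|_2\leq C\eps^2\|h\|_2$ for any $h\in\mathcal H^m$ of sum zero.
\end{lemma}

\begin{proof}
With $q_a=Z_aZ_a^*$ we have:
$$(N_Z^*N_Zh)_a=\sum_b\Tr(q_a(h_a-h_b)q_b)+\sum_b\Tr(q_b(h_a-h_b)q_a)$$

The involution of $\mathcal H$ exchanges the two sums, and $N_Z^*N_Zh-2h$ has sum zero. So it is enough to show that the first sum, namely
\begin{equation}\label{half}
\Tr(q_a)h_a-\Tr(q_ah_a(1-e))-\Tr\Big(q_a\sum_bh_bq_b\Big)
\end{equation}
is $h$ plus a constant tuple, up to an error $C\eps^2\|h\|_2$.

Let $(r_b)$ be any family of orthogonal projections of $M_n(M)$ with $\|\Tr(r_b)\|\leq C$. Set $K=\sum_bh_br_b$, so that $\|K\|_2\leq C\|h\|_2$. We claim that:
\begin{equation}\label{claim}
\sum_a\|\Tr((q_a-e/m)K)\|_2^2\leq C\eps^4\|h\|_2^2
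\end{equation}

The kernel $h\to(\Tr(q_aK))_a$ is a matrix over $\mathcal P\otimes M^{op}$, and $E_B(q_a)=e/m$. We apply Lemma 4 (2) to its first leg, the second one being treated as a coefficient. Since $d_Sq_a=ZSe_{aa}Z^*-Ze_{aa}SZ^*$, we have to bound by a constant the operators
$$h\to\big(\Tr(x^a\ell y^aK)\big)_a\quad,\quad k\to\Big(\sum_a\Tr(x^a\ell y^ak_ar_b)\Big)_b$$
where $(x^a,y^a)$ is either $(Z,e_{aa}Z^*)$ or $(Ze_{aa},Z^*)$. The operators on the right are the adjoints of the terms containing $\ell^*$. Here the first leg of $\mathcal H$ is enlarged into the Fock space. The relations satisfied by $\ell$ give, for any $m\times n$ matrix of vectors $\zeta$:
$$\|\Tr(x\ell\zeta)\|^2\leq\|\tau(xx^*)\|\,\|\zeta\|_2^2$$

Moreover, two such vectors, with coefficients $x$ and $x'$, are orthogonal when $x'x^*=0$. In the first case the two squared norms are therefore at most:
$$\sum_a\|e_{aa}Z^*K\|_2^2\leq\|K\|_2^2\quad,\quad\Big\|\sum_ae_{aa}Z^*k_a\Big\|_2^2\leq\rho(Z)^2\|k\|_2^2$$

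In the second case we have $\|\tau(q_a)\|\leq1/m$, and they are at most:
$$\sum_a\frac1m\|Z^*K\|_2^2\leq\|K\|_2^2\quad,\quad\sum_a\frac1m\|Z^*k_a\|_2^2=\|k\|_2^2$$

This proves (\ref{claim}). With $r_b=q_b$, it shows that the last term in (\ref{half}) is constant in $a$, up to the allowed error. With the single projection $r=1-e$, and with $\|\Tr(eK)\|_2\leq\sqrt n\|K\|_2$, it shows that the middle term has norm at most $C\eps^2\|h_a\|_2$. The first term is handled by (\ref{default}).
\end{proof}

Let $\mathcal L_0\subset\mathcal L$ consist of the tuples of sum zero. The same estimate holds there:

\begin{lemma}
$N_Z^*N_Z-2$ has norm at most $C\eps^2$ on $\mathcal L_0$, and also on the closure of $\mathcal L_0$ in $L^2(M)^m$. This closure consists of all the invariant tuples having sum zero and entries of trace zero.
\end{lemma}

\begin{proof}
It is enough to consider $\lambda\in\mathcal L_0$ self-adjoint, with $\|d\lambda\|=1$. Set $X=N_Z\lambda$. By Lemma 5 (1,3) we have $\|X\|\leq C\eps^2$ and $\|dX-N_Zd\lambda\|\leq C\eps^2$. By Lemma 5 (2) we get $\rho(ZX)\leq C\eps^2$. Now $N_Z^*X=\beta(ZX,Z)+\beta(Z,ZX)$, so:
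$$\|d(N_Z^*X)-N_Z^*dX\|\leq2\rho(Z)\|X\|+2\rho(ZX)\leq C\eps^2$$

Together with Lemma 6, this gives the first assertion.

The operator $T=N_Z^*N_Z-2$ is self-adjoint on $L^2(M)^m$, and for $\lambda\in\mathcal L_0$ we have just seen that $\limsup\|T^k\lambda\|_2^{1/k}\leq C\eps^2$. Thus the spectral measure of $\lambda$ is supported by $[-C\eps^2,C\eps^2]$. (This argument is due to Krein.) The last assertion follows by averaging polynomials in the entries of $Z$ with the Haar state.
\end{proof}

From now on $n$ is larger than a suitable absolute constant. We can now project $Z$ on the balanced matrices:

\begin{proposition}
There exist an isometry $W\in\mathcal X$ with range $e$ and a self-adjoint tuple $\lambda\in\mathcal L_0$ such that, with $N=N_W$:
\begin{enumerate}
\item $\nu(W)=0$ and $Z=We^{N\lambda}$.
\item $\|\lambda_a\|\leq C\eps^2$ and $\|\lambda\cdot W\|\leq C\eps^2$.
\item $\|Nh\|_2\geq\|h\|_2$ for any $h\in\mathcal H^m$ of sum zero, and for any invariant $h\in(M*L)^m$ having sum zero and entries of trace zero.
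\item The algebra $A$ generated by the entries of $W$ is isomorphic to $\mathcal F*L(F_m)$, by an isomorphism which is the identity on $B$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) On the real Banach space of pairs $(X,\lambda)$, with $X\in\mathcal A$ skew-adjoint and $\lambda\in\mathcal L_0$ self-adjoint, consider the map:
$$G(X,\lambda)=(X-N_W\lambda,\ \nu(W))\quad,\quad W=Ze^{-X}$$

By Lemma 5 its first two derivatives are bounded by $C$ on the unit ball, and by (\ref{default}) we have $\|G(0)\|_*\leq C\eps$. Its derivative at 0 is $(X,\lambda)\to(X-N_Z\lambda,-N_Z^*X)$, which by Lemma 7 has an inverse of norm at most $C$. Thus the iteration of $id-G'(0)^{-1}G$ converges to a zero of $G$, of norm at most $C\eps$.

(2) We have $\|d\lambda\|\leq C$ and $\|W-Z\|_*\leq C\eps$, so $\|dW\|\leq C$, and Lemma 5 (1,3) applies.

(3) By Lemma 5 (2) we have $\rho(W-Z)\leq C\eps$. Thus $N-N_Z$ has norm at most $C\eps$ on any bimodule. The first assertion follows from Lemma 6. For the second one, we apply Lemma 7 to $E_M(h)$, and the first assertion to $h-E_M(h)$, using (E).

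(4) The projections $W_aW_a^*$, together with $1-e$ if $m=n-1$, form a covariant balanced flag. By Lemma 1 they generate a copy of $\mathcal F$ containing $B$, that we identify with $\mathcal F$. As for $W_0$, we can write $W_a=y_at_a$, where $y_a$ is an isometric column over $\mathcal F$ and $t_a\in A$ is unitary.

Let $D=diag(z_1,\ldots,z_m)$, with $z_a$ free Haar unitaries, free from $M$. By (C) there is an embedding $\pi$ of $M$, identical on $B$, with $\pi(Z)=ZD$. The pairs satisfying $\pi(X)=D^*XD$ and $\pi(\lambda)=\lambda$ form a closed subspace, stable under $G$ and $G'(0)^{-1}$. Hence $\pi(W)=WD$. Thus $\pi(A)$ is generated by $\mathcal F$ and by the elements $t_az_a$, which are free Haar unitaries, free from $M$.
\end{proof}

By (1), $M$ is generated by $A$ and $\lambda$. It remains to split off $\lambda$.

\section{The Jacobian}

Let $\widetilde M=M*L$. In this section and in the next one, all the tuples have sum zero. By choosing an orthonormal basis of the corresponding hyperplane of $\mathbb R^m$, we can also view them as arbitrary $(m-1)$-tuples.

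Let $Q$ be the projection of $M_m(\mathcal H)$ onto the range of $N$. By Proposition 2 (3), it is a norm limit of polynomials in $NN^*$. To a tuple $\mu$ over $\widetilde M$ we associate two kernels on $m\times m$ matrices, both linear in $\mu$. The first one is $a_\mu\omega=[N\mu,\omega]$. The second one, $R_\mu\omega$, is the derivative of $N_W\mu$ in the direction $\delta W=W\omega$, $\delta W^*=-\omega W^*$. For $\mu$ self-adjoint, and with $K=W^*(\mu\cdot W)$, we have:
\begin{equation}\label{R}
(R_\mu\omega)_{ab}=-(\omega K+K^*\omega)_{ab}+\sum_c(W_a^*\mu_bW_c)\,\omega_{cb}+\sum_c\omega_{ac}\,(W_c^*\mu_aW_b)
\end{equation}

The two sums define self-adjoint kernels, and $N\mu=K-K^*$. Thus $R_\mu-R_\mu^*=a_\mu$.

Let $\Omega$ be the open convex set given by $\|a_\mu\|+\|R_\mu\|<\eps$. By Proposition 2 (2) we have $\lambda\in\frac12\Omega$. For $\mu\in\Omega$ we set:
$$I_\mu=\int_0^1e^{-ta_\mu}dt\quad,\quad J_\mu=(e^{-a_\mu}+I_\mu R_\mu)(1-Q)+I_\mu Q$$
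$$\Psi(\mu)=-\TR\log J_\mu$$

Here $\log J_\mu$ is a universal noncommutative series in $a_\mu,R_\mu,Q$, absolutely convergent as soon as $\|a_\mu\|+\|R_\mu\|$ is less than a certain absolute constant. We denote by $\partial_h$ the derivative with respect to $\mu$ in the direction $h$, and we define the gradient $\xi$ by $\partial_h\Psi(\mu)=\sum_a\tau(\xi(\mu)_ah_a)$.

By a {\em polynomial} we mean from now on a noncommutative polynomial with coefficients in the $*$-algebra generated by the entries of $W$. A {\em trace polynomial} is a sum of terms $f_0\tau(f_1)\ldots\tau(f_k)$, where the $f_j$ are polynomials.

\begin{lemma}
$\xi$ is a uniform limit of trace polynomials on the bounded subsets of $\Omega$, and is bounded and Lipschitz on $\Omega$ for the operator norm. It maps self-adjoint tuples to self-adjoint tuples, and invariant self-adjoint tuples to invariant tuples.
\end{lemma}

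\begin{proof}
By cyclicity of $\TR$ we have $\partial_h\Psi=\TR(Ta_h)+\TR(T'R_h)$, where $T,T'$ are convergent series in $a_\mu,R_\mu,Q$. Thus $\xi$ is obtained from their entries by applying $id\otimes\tau$ or $\tau\otimes id$, and multiplying by entries of $W,W^*$. This gives the first assertion, with constants depending on $n$.

For $\mu$ self-adjoint, $a_\mu,R_\mu,Q$ commute with the involution $\omega\to\omega^*$, so $\Psi(\mu)$ is real.

Assume in addition that $\mu$ is invariant, and let $S$ be as in section 3, free from $M_m(\widetilde M)$, with the trivial coaction. If $y$ is an invariant element, so are $W_a^*yW_b$ and $\Tr(W_ayW_b^*)$. Thus $a_\mu,R_\mu,NN^*$ preserve the invariant matrices, and so does any polynomial $T$ in these kernels. By (\ref{trace}), $\TR(a_hT)$ and $\TR(R_hT)$ are then sums of terms $\tau(yW_a^*h_bW_c)$, with $y$ invariant. The gradient of such a term involves only the invariant element $E_{\widetilde M}\Tr(W_cyW_a^*)$. We conclude by approximation.
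\end{proof}

The next result says that $\xi(\lambda)$ is the conjugate system of $\lambda$ relative to $A$, in the sense of Voiculescu:

\begin{proposition}
For any tuple $f$ of polynomials in $\lambda$ we have
$$\sum_a\tau(\xi(\lambda)_af_a)=\TR(\partial f)$$
where $\partial f$ is the kernel $k\to\partial_kf$, i.e. the matrix of free difference quotients.
\end{proposition}

\begin{proof}
For $Y\in M_m(\mathcal H)$ set $\omega=W^*d_YW$ and $k=d_Y\lambda$. Then $d_YW=W\omega$ and $d_YW^*=-\omega W^*$. From $\nu(W)=0$ we get $N^*\omega=0$, i.e. $Q\omega=0$. By differentiating $Z=We^{N\lambda}$ we obtain:
$$Y=e^{-a_\lambda}\omega+I_\lambda(R_\lambda\omega+Nk)=J_\lambda(\omega+Nk)$$

The kernel $J_\lambda$ is invertible, and $N$ is injective on our tuples. Hence $Y=I_\lambda Nk$ corresponds to the pair $(0,k)$, and so $df\circ I_\lambda N=\partial f$.

We apply Lemma 4 (1) to $x=I_\lambda Nf$. Write $g=e^{N\lambda}$. Let $\delta_1$ be the variation of $(W,\lambda)$ in the direction $(W\omega,k)$, and $\delta_2$ the one in the direction $(0,f)$, where $\omega,k,f$ are treated as constants. Then:
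$$Y=g^{-1}\omega g+g^{-1}\delta_1g\quad,\quad x=g^{-1}\delta_2g$$

Since $\delta_1\delta_2g=\delta_2\delta_1g$, we have $\delta_1x=\delta_2Y+[x,Y]$. Taking into account the variation of $f$, this reads:
$$d_Yx=I_\lambda N\,d_Yf+(\partial_fJ)_\lambda J_\lambda^{-1}Y+[x,Y]$$

The kernel $Y\to[x,Y]$ has trace zero. Thus $0=\TR(dx)=\TR(\partial f)-\partial_f\Psi(\lambda)$.
\end{proof}

We come now to the convexity:

\begin{proposition}
For $\mu\in\Omega$ and $h,k$, all of them self-adjoint, we have:
$$|\partial_h\partial_k\Psi(\mu)|\leq Cm\|h\|_2\|k\|_2\quad,\quad\partial_h^2\Psi(\mu)\geq\frac m2\|Nh\|_2^2-C\eps m\|h\|_2^2$$
\end{proposition}

\begin{proof}
Since $\rho(W)=1$, the matrices $K=W^*(h\cdot W)$ and $Nh$ have $L^2$-norm at most $2\|h\|_2$. The diagonal of $Nh$ is zero, so (E) gives:
$$\|a_h\|_{HS}^2=2m\|Nh\|_2^2$$

In (\ref{R}), the two multiplications have squared $HS$ norm $m\|K\|_2^2$, and the two sums have squared $HS$ norm $\sum_b\|W^*h_bW\|_2^2\leq n\|h\|_2^2$. Thus:
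\begin{equation}\label{HS}
\|a_h\|_{HS}+\|R_h\|_{HS}\leq C\sqrt m\,\|h\|_2
\end{equation}

On the normal directions we claim a better bound:
\begin{equation}\label{HSQ}
\|a_hQ\|_{HS}+\|R_hQ\|_{HS}\leq C\|h\|_2
\end{equation}

Since $Q\leq NN^*$, we can replace $Q$ by $N$. We have $\|N\|_{rc}\leq2\|\Lambda_W\|_{rc}\leq2$, so $N$ followed by the left or right multiplication by a matrix $y$ has $HS$ norm at most $2\|y\|_2$. This deals with $a_h$ and with the first term in (\ref{R}). The two sums in (\ref{R}) are exchanged by the involution. The first one is $\omega\to W^*(h\cdot W\omega)$, and for $\omega=Nk$ the $b$-th column of $h\cdot W\omega$ is:
$$h_b\,e\,k_bW_b-\sum_ch_b\,q_c\,k_cW_b\quad,\quad q_c=W_cW_c^*$$

By Lemma 1 we have $\tau(q_b)=1/n$. So the two kernels appearing here have squared $HS$ norms $n^{-1}\sum_b\|h_be\|_2^2$ and $n^{-1}\sum_{bc}\|h_bq_c\|_2^2$, both at most $\|h\|_2^2$. This proves (\ref{HSQ}).

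Now $\partial_h\partial_k\Psi(\mu)$ is a convergent series of traces of words, containing one letter $a_h$ or $R_h$, one letter $a_k$ or $R_k$, and other letters among $a_\mu,R_\mu,Q$. Thus (\ref{HS}) gives the first assertion.

For $k=h$, the words which contain $a_\mu$ or $R_\mu$ contribute at most $C\eps m\|h\|_2^2$ in absolute value. Among the others, those which contain $Q$ contribute at most $C\sqrt m\|h\|_2^2$, by (\ref{HS}) and (\ref{HSQ}). What is left is twice the quadratic part of $-\TR\log J$, where, with $a=a_h$ and $R=R_h$:
$$J=e^{-a}+I_hR=1+(R-a)+\frac12(a^2-aR)+\ldots$$

This equals $\TR((R-a)^2-a^2+aR)=\TR(R^2-aR)$. We have $R=H+a/2$, with $H$ self-adjoint and $a$ skew-adjoint, so:
$$\TR(R^2-aR)=\|H\|_{HS}^2+\frac14\|a\|_{HS}^2\geq\frac m2\|Nh\|_2^2$$

This gives the second assertion.
\end{proof}

{\bf Remark.} In the last formula $H$ is, up to the normal directions, the second fundamental form of the balanced matrices, and $\|a\|_{HS}^2/4$ is the Ricci curvature of the unitary group. The function $\Psi$ need not be convex in all the directions, since $N$ kills the scalar tuples. This is why we keep track of invariance.

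\section{Splitting off the normal variables}

Let $\sigma$ be a standard semicircular system with $m-1$ elements, taken among the free generators of $L$. Following \cite{voi}, \cite{sh1}, we consider the equations:
\begin{equation}\label{flow}
\dot\mu_t=\sigma_t\quad,\quad\dot\sigma_t=-\xi(\mu_t)\quad,\quad\sigma_0=\sigma
\end{equation}

By Lemma 8 there is $t_0>0$ such that, for any self-adjoint $\mu_0\in\frac12\Omega$, the solution exists and satisfies $\mu_t\in\Omega$ for $|t|\leq t_0$. It is self-adjoint, it belongs to the algebra generated by $A,\mu_0,\sigma$, and it is invariant if $\mu_0$ is.

\begin{lemma}
For $\mu_0=\lambda$ there is an automorphism of $M*W^*(\sigma)$, identical on $A$, which maps $(\lambda,\sigma)\to(\mu_t,\sigma_t)$.
\end{lemma}

\begin{proof}
Let $\Delta$ be the derivative along the vector field (\ref{flow}). Let $f$ be a polynomial in $(\mu,\sigma)$, and let $f^\mu,f^\sigma$ be its cyclic gradients. Proposition 3 extends to polynomials in $\lambda$ and $\sigma$, because conjugate variables do not change when a free algebra is adjoined. The conjugate system of $\sigma$ relative to $M$ is $\sigma$. So at the point $(\lambda,\sigma)$ we have:
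\begin{eqnarray*}
\tau(\Delta f)
&=&\sum_a\tau(\sigma_af^\mu_a)-\sum_a\tau(\xi(\lambda)_af^\sigma_a)\\
&=&\sum_a(\tau\otimes\tau)(\partial_{\sigma_a}f^\mu_a-\partial_{\mu_a}f^\sigma_a)
\end{eqnarray*}

This is zero. Indeed, for a monomial written on a circle, both terms are the sum, over the pairs of occurrences of $\mu_a$ and $\sigma_a$, of the product of the traces of the two arcs between them.

By the Leibniz rule, $\tau(\Delta f)$ vanishes at $(\lambda,\sigma)$ for any trace polynomial. By the Cauchy estimates, it vanishes for any uniform limit of trace polynomials on a complex neighbourhood of this point. By Lemma 8, the class of such limits is stable under $\Delta$. Therefore, for any polynomial $f$, the analytic function $t\to\tau(f(\mu_t,\sigma_t))$ has all its derivatives zero at $t=0$, and is constant. We obtain an endomorphism, which is onto because (\ref{flow}) can be solved backwards.
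\end{proof}

This flow brings the initial conditions closer:

\begin{lemma}
There exist $t\in(0,t_0]$ and $r<1$ with the following property. Let $\mu_0,\mu_0'\in\frac12\Omega$ be self-adjoint and invariant, with $\tau(\mu_0)=\tau(\mu_0')$. Then the corresponding solutions satisfy $\|\mu_t-\mu_t'\|_2\leq r\|\mu_0-\mu_0'\|_2$.
\end{lemma}

\begin{proof}
Set $h_s=\mu_s-\mu_s'$, so that $\dot h_0=0$ and $\ddot h_s=\xi(\mu_s')-\xi(\mu_s)$. By Proposition 4, $\xi$ is Lipschitz in $L^2$-norm on the self-adjoint part of $\Omega$. Thus, with $c$ depending only on $n$:
$$\|\dot h_s\|_2\leq cs\|h_0\|_2\quad,\quad\|h_s-h_0\|_2\leq cs^2\|h_0\|_2$$

Proposition 2 (3) gives $\|Nh_0\|_2\geq\|h_0\|_2$. By integrating the second inequality in Proposition 4 along the segment from $\mu_s'$ to $\mu_s$, we get
$$\frac{d^2}{ds^2}\|h_s\|_2^2\leq2\|\dot h_s\|_2^2-m\|Nh_s\|_2^2+C\eps m\|h_s\|_2^2\leq-\|h_0\|_2^2$$
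for $0\leq s\leq t$, where $t$ depends only on $n$. We take $r^2=1-t^2/2$.
\end{proof}

We can now conclude:

\begin{proof}(of Theorem 2) Let $\sigma^1,\sigma^2,\ldots$ be free copies of $\sigma$ which generate $L$. Let $\theta_j$ be the automorphism in Lemma 9 for $\sigma^j$, at the time $t$ in Lemma 10, extended to $M*L$ by the identity on the other copies. Set $\Theta_j=\theta_1\ldots\theta_j$ and $\lambda^j=\Theta_j(\lambda)$. Then $\lambda^j$ is the solution at time $t$ of (\ref{flow}), started from $(\lambda^{j-1},\sigma^j)$. So it is invariant. It belongs to $\frac12\Omega$, because $\Theta_j$ fixes $A$.

Let $E$ be the expectation onto $A*L$. The tuple $E(\lambda^{j-1})$ is self-adjoint and invariant, and has the same trace as $\lambda^{j-1}$. It belongs to $\frac12\Omega$, as one sees by applying $E\otimes E$ to the kernels which define $\Omega$. The solution started from $(E(\lambda^{j-1}),\sigma^j)$ stays in $A*L$. Thus Lemma 10 gives:
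$$\|\lambda^j-E(\lambda^j)\|_2\leq r\,\|\lambda^{j-1}-E(\lambda^{j-1})\|_2$$

Since $A$ and $\lambda$ generate $M$, the distance from $\Theta_j(z)$ to $A*L$ tends to 0, for any $z\in M$.

We apply now (D) to $A\subset A*L\subset M*L$. By approximation, we can assume that the given elements involve only finitely many free generators of $L$, generating an algebra $L'$. We perform the above construction with the remaining generators. Then $\Theta_j$ is the identity on $A*L'$, and for $j$ large it brings any given element of $M*L'$ close to $A*L$. Thus $\theta=\Theta_j^{-1}$ is as required, and we obtain an isomorphism $A*L\simeq M*L$, identical on $A$.

Together with Proposition 2 (4), this gives isomorphisms identical on $B$:
$$\mathcal F*L\simeq A*L\simeq M*L\simeq B*L$$

The case $B=\mathbb C$ is the first assertion. The case $B=B_n$ is the second one for $a=n$, and the other values of $a$ follow by permuting the columns of $u$.
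\end{proof}

{\bf Remark.} The isomorphism in Theorem 1 is built by exhausting a tree from a chosen root, so it gives no control on the action of $F_n$. This is where the method stops short of deciding whether $A_u(I_n)_{red}''\simeq L(F_2)$.

\end{document}
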